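\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\en}{{\sf e}}
\newcommand{\bb}{{\sf b}}
\newcommand{\cE}{\mathcal E}

\title{\Large\sf No finite time blowup with bounded energy\\ for the critical Fujita equation in 6D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We study the 6D energy critical heat equation $u_t=\Delta u+|u|u$ with no assumption on the symmetry, the sign or the size of the data. We prove that bubbling alone cannot create a singularity in finite time: at every blowup point $a$,
\[
(T-t)\,u(a+y\sqrt{T-t},t)\to\pm1\qquad(y\ne0).
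\]
Hence the energy tends to $-\infty$, the critical norm blows up, and every solution bounded in $\dot H^1(\R^6)$ is global. These statements are false in dimensions $3$, $4$ and $5$. The proof rests on a speed limit for the radius $\lambda(t)$ of an arbitrary cluster of bubbles. It also shows that
\begin{itemize}
\item $\lambda(t)\ge(T-t)^{\frac54+o(1)}$ at every type II blowup point,
\item $\lambda(t)\le C\exp\big((\frac54+o(1))\int_1^t|e^{s\Delta}u_0(0)|ds\big)$ for every global $\dot H^1$-solution.
\end{itemize}
Both constants $\frac54$ are optimal. In particular, the oscillation found by Harada cannot occur for any solution with data in $H^1(\R^6)$.
\end{abstract}

\section{Introduction}
We consider the Cauchy problem
\begin{equation}\label{eq}
\begin{cases}
u_t=\Delta u+|u|^{p-1}u&\text{in }\R^n\times(0,T),\\
u(x,0)=u_0(x)&\text{on }\R^n,
\end{cases}
\qquad p=\tfrac{n+2}{n-2},
\end{equation}
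where $T\in(0,\infty]$ is the maximal existence time. It is locally well posed in $L^\infty$, in $L^{p+1}$ and in $\dot H^1$ (see \cite{BC,CMR}), and $\|u(t)\|_\infty\to\infty$ as $t\to T$ if $T<\infty$. For data in $\dot H^1$ the energy
\[
E[u]=\frac12\int|\nabla u|^2dx-\frac1{p+1}\int|u|^{p+1}dx
\]
satisfies $\frac d{dt}E[u(t)]=-\|u_t\|_2^2$.

A solution can become large in two ways. It can follow the ODE $u_t=|u|^{p-1}u$. Blowup at the rate of this ODE is called type I, and any other blowup is called type II. It can also concentrate a steady state of finite energy, called a bubble, such as the ground state
\[
{\sf Q}(x)=\big(1+\tfrac{|x|^2}{n(n-2)}\big)^{-\frac{n-2}2}.
\]
Concentration does not change the energy of a bubble. This leads to a basic question.
\begin{quote}
Can a solution blow up in finite time while its energy stays bounded?
\end{quote}
A closely related question of Brezis - Cazenave \cite{BC} asks whether the scale invariant Lebesgue norm, here the $L^{p+1}$ norm, must blow up at time $T$. This norm does blow up for type I solutions (Mizoguchi - Souplet \cite{MS}), and it is unbounded for all supercritical powers (Miura - Takahashi \cite{MT}). For the critical power, the following answers to the first question are known.
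\begin{itemize}
\item $n=3,4,5$: yes. This was predicted by Filippas - Herrero - Vel\'azquez \cite{FHV} and proved in \cite{Sch,PMW,PMWZZ}.
\item $n\ge7$: no for data near ${\sf Q}$ (Collot - Merle - Rapha\"el \cite{CMR}), for nonnegative data (Wang - Wei \cite{WW}), and for radial solutions bounded in $\dot H^1$ (Kim - Merle \cite{KM1}). See \cite{KM2} for several ground states without symmetry.
\item $n=6$: no for $H^1$ data near ${\sf Q}$ (Harada \cite{H2}), and for radial solutions bounded in $\dot H^1$ (Jeong - Kim \cite{JK}).
\end{itemize}

Dimension six is the borderline. Here a ground state of scale $\lambda$, placed on a background of height $\bb(t)$, moves according to
\begin{equation}\label{law}
\tfrac{\dot\lambda}{\lambda}=\tfrac54\,\bb(t).
\end{equation}
Taking $\bb=-\frac1{T-t}$, Harada \cite{H1} constructed a type II blowup. Taking for $\bb$ the heat flow of a slowly decaying tail, he constructed in \cite{H3} global $\dot H^1$-solutions whose scale tends to infinity, tends to zero, or oscillates between the two. The same phenomenon had been found for harmonic maps by Gustafson - Nakanishi - Tsai \cite{GNT}. Jeong - Kim \cite{JK} proved that the tail determines the largest scale of every radial solution bounded in $\dot H^1(\R^6)$.

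In all these works the bubbles are copies of $\pm{\sf Q}$, whose linearized operator is well understood. The bubbles of a general solution (see Aryan \cite{A}) may be sign-changing steady states. These are not classified and are not known to be nondegenerate. Several of them may also interact at different points and scales.

In this paper we answer both questions for all solutions in $\R^6$. We show that \eqref{law} survives, as an inequality with the same constant, for an arbitrary cluster of arbitrary bubbles.

\section{Main Result}
From now on $n=6$ and $p=2$. A point $a$ is a blowup point if $u$ is unbounded in every neighborhood of $(a,T)$.

\begin{thm}[Every Singularity Has the ODE Profile]\label{T1}
Let $u_0\in L^\infty(\R^6)$ and $T<\infty$, and let $a$ be a blowup point. Then there exists $\kappa\in\{1,-1\}$ such that
\begin{equation}\label{conv}
\lim_{t\to T}(T-t)\,u(a+y\sqrt{T-t},t)=\kappa
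\end{equation}
in $L^2_{\rm loc}(\R^6)$ and in $C^1_{\rm loc}(\R^6\setminus\{0\})$.
\end{thm}

\begin{thm}[No Blowup with Bounded Energy]\label{T2}
\
\begin{enumerate}[\rm(i)]
\item If $u_0\in L^3(\R^6)$ and $T<\infty$, then $\lim_{t\to T}\|u(t)\|_{L^3}=\infty$.
\item If $u_0\in\dot H^1(\R^6)$ and $T<\infty$, then
\[
\lim_{t\to T}\frac{E[u(t)]}{|\log(T-t)|}=-\infty.
\]
In particular, every solution that is bounded in $\dot H^1(\R^6)$ along some sequence $t_k\to T$ is global.
\item The existence time $T:\dot H^1(\R^6)\to(0,\infty]$ is continuous. In particular, finite time blowup is stable under perturbation of the data.
\end{enumerate}
\end{thm}

The next two results describe the bubbles. Let $\ve_0>0$ be the small absolute constant fixed in Section \ref{S4}. We define the bubbling radius around $a$ by
\begin{equation}\label{radius}
\lambda(t;a,\varrho)=\max\big\{|x|\le\varrho\,;\ |x|^2|u(a+x,t)|+|x|^3|\nabla u(a+x,t)|\ge\ve_0\big\},
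\end{equation}
where the maximum is taken over the values $|x|$, and $\max\emptyset=0$. For $u=\mu^{-2}{\sf Q}(\frac{x-z}\mu)$ and large $\varrho$, it is comparable to $\mu+|z-a|$. In general it bounds both the scales of the bubbles and their distances from $a$.

\begin{thm}[Speed of Type II Blowup]\label{T3}
In the setting of Theorem \ref{T1}, put $\lambda(t)=\lambda(t;a,\ve_0\sqrt{T-t})$. Exactly one of the following holds.
\begin{enumerate}[\rm(i)]
\item $\lambda(t)=0$ for all $t$ near $T$, and \eqref{conv} holds locally uniformly on $\R^6$.
\item $\lambda(t)>0$ for all $t$ near $T$, the blowup is of type II, and
\[
(T-t)^{\frac54+o(1)}\le\lambda(t)=o(\sqrt{T-t})\quad\text{as }t\to T.
\]
\end{enumerate}
\end{thm}

\begin{thm}[Global $\dot H^1$-Solutions]\label{T4}
Let $u_0\in\dot H^1(\R^6)$ and $T=\infty$. Fix $a\in\R^6$, and put $\lambda(t)=\lambda(t;a,\sqrt t)$ and $\theta(\cdot,t)=e^{t\Delta}u_0$.
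\begin{enumerate}[\rm(i)]
\item For every $\nu>0$ there exists $C>0$ such that
\[
\lambda(t)\le C\exp\Big(\big(\tfrac54+\nu\big)\int_1^t|\theta(a,s)|ds\Big)\quad\text{for }t\ge1.
\]
In particular, $\lambda(t)\le e^{o(\sqrt{\log t})}$.
\item If $\lim_{t\to\infty}E[u(t)]>0$, then $\lambda(t)=t^{o(1)}$.
\item If $\int_1^\infty|\theta(a,s)|ds<\infty$, for instance if $u_0\in H^1(\R^6)$, then there exists $C>0$ such that
\[
\limsup_{t\to\infty}\lambda(t)\le C\liminf_{t\to\infty}\lambda(t)<\infty.
\]
\end{enumerate}
\end{thm}

\begin{rem}
The analogues of Theorem \ref{T1} and of Theorem \ref{T2} {\rm(i) - (ii)} fail for $n=3,4,5$ by {\rm\cite{Sch,PMW,PMWZZ}}. The scale of the solution in {\rm\cite{H1}} is $(T-t)^{\frac54}$ times a power of $|\log(T-t)|$. Thus the convergence in Theorem \ref{T1} need not be uniform near $y=0$, and the exponent in Theorem \ref{T3} is optimal. The positive solutions in {\rm\cite{H3}} obey \eqref{law} with $\bb=\theta(0,t)$ up to an integrable error, and $\log\lambda(t)$ is of order $(\log t)^{1-\beta}$, where $\beta\in(\frac12,1)$ is arbitrary. Thus the constant $\frac54$ and the power $\frac12$ of $\log t$ in Theorem \ref{T4} are optimal.
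\end{rem}

\begin{rem}
We control the outer radius of the cluster only, and not the smaller bubbles inside it. Theorem \ref{T4} {\rm(iii)} excludes spreading, escape to infinity and oscillation as in {\rm\cite{H3}} for all $H^1$ data. It does not exclude a decay $\lambda(t)\to0$ slower than every power. For radial solutions, {\rm\cite{JK}} gives an exact law.
\end{rem}

We do not linearize around a bubble. Instead we follow the second moment of the energy density. Its evolution is given by an exact identity, and it is comparable to $\lambda^2$ whatever the bubbles are. The strategy of combining a weighted energy identity with decay estimates outside the outermost scale is inspired by Waldron's proof of long time existence for the 4D Yang - Mills flow \cite{Wal}. Harnack type inequalities for the scale of a positive bubble, for $n\ge7$, appear in \cite{WW}.

Section \ref{S5} explains the mechanism formally. Sections \ref{S6} - \ref{S9} prove it in one parabolic cylinder, and Section \ref{S10} derives the theorems.

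\section{Preliminary}\label{S3}
\subsection{Notation}
We write $r=|x|$, $B(a,R)=\{x;|x-a|<R\}$ and $B_R=B(0,R)$. We fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. The heat kernel is $G(x,t)$. We put
\[
\Lambda u=2u+x\cdot\nabla u,\qquad\en=\en(u)=\tfrac12|\nabla u|^2-\tfrac13|u|^3.
\]
We often use $\Delta r^{-k}=k(k-4)r^{-k-2}$. A solution is a classical solution on $\R^6$ times an interval, with $u$ and $\nabla u$ bounded on compact time intervals. This holds for positive times in all four theorems. The function $v=u_t$ is a classical solution of $v_t=\Delta v+2|u|v$. The equation is invariant under the rescaling $u\mapsto\mu^2u(\mu x,\mu^2t)$.

\subsection{Local Identities}
For $\varphi\in C_c^\infty(\R^6)$, every solution satisfies
\begin{equation}\label{locE}
\frac d{dt}\int\en\varphi=-\int\varphi u_t^2-\int u_t\nabla u\cdot\nabla\varphi.
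\end{equation}
For any $C^2$ function $u$, put $g=\Delta u+|u|u$. Multiplication by $\varphi u$ gives
\begin{equation}\label{Neh}
\int\en\varphi=\frac16\int\varphi|\nabla u|^2+\frac16\int u^2\Delta\varphi-\frac13\int\varphi ug.
\end{equation}
Since $g\Lambda u={\rm div}(\Lambda u\nabla u-\en x)$, we have for radial $\varphi$ the Pohozaev identity
\begin{equation}\label{Poh}
\int\varphi g\Lambda u=-\int\varphi_r\,(u_r\Lambda u-r\en).
\end{equation}
For a radial weight $\phi$, which may depend on $t$, we define
\[
F_\phi=\int\en\phi-\int\frac{\phi_r}ru^2.
\]
It follows from \eqref{locE} that
\begin{equation}\label{dF}
\frac d{dt}F_\phi=-\int\phi u_t^2-\int\frac{\phi_r}ru_t\Lambda u+F_{\phi_t}.
\end{equation}
Our main quantity is the truncated second moment
\[
V_\rho(t)=F_{\phi_\rho}[u(t)],\qquad\phi_\rho=r^2\chi(\tfrac r\rho).
\]
The function $\eta_\rho=r^{-1}\pa_r\phi_\rho$ is equal to $2$ on $B_\rho$ and vanishes outside $B_{2\rho}$. Moreover $\int\eta_\rho=-4\int\chi(\frac r\rho)=-c\rho^6$ with $c>0$.

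The next lemma is the source of the constant $\frac54$.

\begin{lem}\label{steady}
Let $\Delta U+|U|U=0$ in $\R^6$, with $|U|+r|\nabla U|=O(r^{-4})$ at infinity. Then
\[
\int U^2\le\frac5{48}\int r^2|\nabla U|^2.
\]
Equality holds for $U={\sf Q}$.
\end{lem}
\begin{proof}
The decay allows us to take $\varphi=r^2$ in \eqref{Neh} and \eqref{Poh}. We get
\[
\frac16\int r^2|\nabla U|^2+2\int U^2=\int r^2\en=\int r^2U_r^2-6\int U^2.
\]
Hence $8\int U^2=\int r^2U_r^2-\frac16\int r^2|\nabla U|^2\le\frac56\int r^2|\nabla U|^2$, with equality for radial $U$.
\end{proof}

\subsection{Estimates in Selfsimilar Variables}
We recall the estimates of Giga - Kohn \cite{GK1,GK2}. Let $u$ be a solution on $[t_0,\sigma)$ and let $a\in\R^6$. Put
\[
w(y,s)=(\sigma-t)u(a+y\sqrt{\sigma-t},t),\qquad s=-\log(\sigma-t).
\]
Then $w_s=\Delta w+|w|w-\frac12\Lambda w$. With $d\gamma=G(y,1)dy$, define
\[
\cE_{a,\sigma}(t)=\int\big(\tfrac12|\nabla w|^2+\tfrac12w^2-\tfrac13|w|^3\big)d\gamma.
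\]
We have
\begin{equation}\label{GKid}
\frac{d\cE}{ds}=-\int w_s^2d\gamma,\qquad
\frac12\frac d{ds}\int w^2d\gamma=-2\cE+\frac13\int|w|^3d\gamma.
\end{equation}
If $(\int w^2d\gamma)^{3/2}>6\cE$ at some time, Jensen's inequality and \eqref{GKid} force $\int w^2d\gamma$ to blow up at a finite $s$, which is impossible. Therefore $\cE\ge0$, and integration of \eqref{GKid} gives
\begin{equation}\label{GK}
\begin{gathered}
\int w^2d\gamma\le(6\cE)^{\frac23},\qquad\int_s^\infty\!\!\int w_s^2d\gamma ds\le\cE,\\
\int_s^{s+2}\!\!\int(|\nabla w|^2+|w|^3)d\gamma ds\le C(\cE+\cE^{\frac23}),
\end{gathered}
\end{equation}
where $\cE$ is evaluated at $s$. Suppose that $\cE_{a,\sigma}(t_0)$ is bounded uniformly in $a\in\R^6$ and in finite $\sigma\in(t_0,T]$. Taking $\sigma=t+2R^2$, we find $M>0$ such that
\begin{equation}\label{M}
\frac1{R^2}\int_{B(a,R)}u(t)^2+\int_{t-R^2}^{t+R^2}\!\!\int_{B(a,R)}\Big(\frac{|\nabla u|^2+|u|^3}{R^2}+u_t^2\Big)\le M
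\end{equation}
whenever $t-R^2\ge t_0$ and $t+2R^2\le T$. The uniform bound on $\cE_{a,\sigma}(t_0)$ holds if $T<\infty$. By Hardy's inequality it also holds if $u(t_0)\in\dot H^1$.

\subsection{Regularity Criteria}
The next two lemmas are variants of known criteria \cite{GK3,CDZ}. We prove them in the form that we need.

\begin{lem}\label{epsreg}
There is an absolute constant $\ve_1>0$ with the following property. Let $u_k$ be solutions on a common open interval containing $[t_0-2\tau,t_0]$. If
\begin{equation}\label{small}
\limsup_{k\to\infty}\frac1\tau\int_{t_0-2\tau}^{t_0-\tau}\!\!\int\Big(|\nabla u_k|^2+\frac{u_k^2}\tau\Big)e^{-\frac{|x-x_0|^2}{16\tau}}dxdt<\ve_1,
\end{equation}
then $u_k$ is uniformly bounded in a neighborhood of $(x_0,t_0)$.
\end{lem}
\begin{proof}
Otherwise, along a subsequence, there are $(x_k,t_k)\to(x_0,t_0)$ with $r_k=|u_k(x_k,t_k)|^{-1/2}\to0$. If $|u_k|>4r_k^{-2}$ somewhere in $B(x_k,r_k)\times(t_k-r_k^2,t_k]$, we move $(x_k,t_k)$ to that point. Each move at least halves $r_k$, so the process stops, and the total displacement tends to zero. Thus we may assume $|u_k|\le4r_k^{-2}$ in this cylinder. The interior gradient estimate gives $\int_{B(x_k,r_k)}u_k(t_k)^2\ge cr_k^2$. By \eqref{GK} and monotonicity, $\cE_{x_k,t_k+r_k^2}(t)\ge c'$ for all $t\le t_k$, with an absolute constant $c'>0$. Averaging over $t\in(t_0-2\tau,t_0-\tau)$ contradicts \eqref{small} if $\ve_1$ is small.
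\end{proof}

\begin{lem}\label{regpoint}
There are absolute constants $\ve_2,C>0$ with the following property. Let $T<\infty$ and $2R^2\le T-t_1$. If $\cE_{x,T}(t_1)\le\ve_2$ for all $x\in B(a,R)$, then $|u|\le CR^{-2}$ in $B(a,\frac R2)\times[T-R^2,T)$.
\end{lem}
\begin{proof}
We claim that $\cE_{x,T}(2t-T)\le\ve_2$ implies $(T-t)|u(x,t)|\le\frac14$. If no $\ve_2$ has this property, rescaling gives solutions $u_k$ on $[-1,1)$ with $\cE_{0,1}(-1)\to0$ and $|u_k(0,0)|>\frac14$. By \eqref{GK} and Lemma \ref{epsreg} with $\tau=\frac14$, the sequence is bounded near $(0,0)$ and tends to zero in $L^2$ there. Interior estimates give $u_k(0,0)\to0$, a contradiction.

Now let $a=0$ and $R=1$. For a small absolute constant $c>0$, the function
\[
\bar u=\tfrac12\big(T-t+c(1-r^2)^2\big)^{-1}
\]
satisfies $\bar u_t\ge\Delta\bar u+\bar u^2$ in $B_1\times[T-1,T)$. By the claim, $|u|\le\bar u$ on the parabolic boundary. The comparison principle completes the proof.
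\end{proof}

\section{Comparison Estimates on an Annulus}\label{S4}
We fix $\ve_0\in(0,\frac1{20})$ so small that the proof of the next lemma works.

\begin{lem}\label{linear}
Let $0<\ell<\frac12$ and $P_\ell=8\ve_0(\ell r^{-3}+r^{-1})$. Let $Z\ge0$ be continuous on $A=\{\ell\le r\le1\}\times[t_1,t_2]$, and let $Z_t-\Delta Z\le P_\ell Z$ in the interior of $A$ in the sense of distributions. If $Z\le m$ on $r=\ell$, then
\[
Z\le4m(\tfrac\ell r)^4+C\|Z\|_{L^1(A)}\quad\text{for }\ell\le r\le\tfrac12,\ t\in[t_1+\tfrac14,t_2],
\]
where $C$ is an absolute constant.
\end{lem}
\begin{proof}
We may assume $m>0$. The function $\bar Z=(\frac\ell r)^4(3-\frac\ell r+r)$ satisfies
\[
-\Delta\bar Z=(\tfrac\ell r)^4(5\ell r^{-3}+3r^{-1})\ge P_\ell\bar Z.
\]
Hence $z=(Z-m\bar Z)_+$ is a subsolution that vanishes near $r=\ell$. We extend $z$ by zero to $r<\ell$, and $P_\ell$ by zero outside the annulus. Since $P_\ell$ is radial,
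\[
\sup_x\int_0^\infty\!\!\int G(x-y,s)P_\ell(y)dyds=\frac14\int_\ell^1P_\ell\,rdr\le4\ve_0\le\frac12.
\]
Let $|x_0|\le\frac12$, $t_0\in[t_1+\frac14,t_2]$ and $Q_R=B(x_0,R)\times(t_0-R^2,t_0]$. For $R<R'\le\frac12$, take a cut off function $\zeta$ that equals $1$ on $Q_{(R+R')/2}$ and vanishes near the parabolic boundary of $Q_{R'}$. Then
\[
(\pa_t-\Delta)(\zeta z)\le P_\ell\zeta z+z(\zeta_t+\Delta\zeta)-2\,{\rm div}(z\nabla\zeta).
\]
Duhamel's formula gives
\[
\sup_{Q_R}z\le\tfrac12\sup_{Q_{R'}}z+C(R'-R)^{-8}\|Z\|_{L^1(A)}.
\]
We iterate this along $R_i=\frac12(1-\vartheta^i)$, $i\ge1$, where $\frac12<\vartheta^8<1$. This yields $z(x_0,t_0)\le C\|Z\|_{L^1(A)}$.
\end{proof}

\begin{lem}\label{elliptic}
Let $u$ be a $C^2$ function with $|u|\le\ve_0r^{-2}$ for $\ell\le r\le R$, and put $g=\Delta u+|u|u$. Then
\[
\int_{\ell<r<R}\frac{(|u|-\ell^2r^{-4})_+^2}{r^4}\le C\int_{\ell<r<R}\big(g^2+R^{-4}u^2\big).
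\]
\end{lem}
\begin{proof}
The function $\bar U=\ve_0(3\ell^2r^{-4}-\ell^3r^{-5})$ satisfies $0<\bar U\le\ell^2r^{-4}$ and $-\Delta\bar U=5\ve_0\ell^3r^{-7}\ge\bar U^2$. The function $z=(|u|-\bar U)_+$ vanishes near $r=\ell$. By Kato's inequality,
\[
-\Delta z^2\le4\ve_0r^{-2}z^2+2z|g|.
\]
We test this with $r^{-2}\tilde\chi$, where $\tilde\chi=\chi(\frac{2r}R)$. Since $-\Delta r^{-2}=4r^{-4}$, we obtain
\[
4(1-\ve_0)\int\tilde\chi\frac{z^2}{r^4}\le2\int\tilde\chi\frac{z|g|}{r^2}+\frac C{R^4}\int z^2.
\]
The lemma follows from the Cauchy - Schwarz inequality and $z\le|u|$.
\end{proof}

\section{Speed of the Bubbling Radius at a Formal Level}\label{S5}
This section is heuristic and is not used in the proofs. Suppose that $u\approx U+\bb(t)$ near the origin, where $U$ is a cluster of bubbles of radius $\lambda$. By \eqref{Neh},
\[
V_\rho\approx\frac16\int r^2|\nabla U|^2\sim\lambda^2\qquad(\lambda\ll\rho\ll1).
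\]
By \eqref{Poh}, the middle term in \eqref{dF} is a flux through $r\sim\rho$. Evaluating it, we find
\[
\dot V_\rho\approx4\bb\int|U|U-\int_{B_\rho}r^2u_t^2.
\]
By Lemma \ref{steady}, the first term is at most $\frac52|\bb|V_\rho$ in absolute value. In dimension $n$ it has size $|\bb|\lambda^{\frac{n-2}2}$, which is much larger than $\lambda^2$ when $n\le5$. Since $u_t$ decays like $r^{-4}$, the second term has size $\lambda^2|\log\lambda|\,\|u_t\|_2^2$. Thus $L=\log\frac1\lambda$ should satisfy
\[
-\tfrac54|\bb|\le\dot L\le\tfrac54|\bb|+C\|u_t\|_2^2\,L.
\]
The upper bound is linear in $L$. Hence $L$ stays finite as long as $\bb$ and the dissipation are integrable in time.

\section{Analytical Formulation of the Problem}\label{S6}
Fix $M>0$. We call $u$ \emph{admissible} if it is a solution on $\R^6\times[-3,3]$ and satisfies \eqref{M} for all $a\in\R^6$, $|t|\le2$ and $R\le1$. An admissible solution comes with a continuous function $\alpha:[-2,2]\to[0,1]$, and we define
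\[
\lambda(t)=\lambda(t;0,1),\qquad
\delta(I)=\int_I\int_{B_1}|u_t-\alpha(t)\Lambda u|^2,\qquad\delta=\delta([-2,2]).
\]
We will take $\alpha=0$ for global solutions. At a blowup point, $\delta$ will be the dissipation in selfsimilar variables. The function $\lambda$ is upper semicontinuous, so it attains its maximum on compact intervals.

In Sections \ref{S6} - \ref{S9}, constants depend only on $M$ unless another dependence is indicated. By \eqref{M}, if $J\subset[-2,2]$ is an interval and $\ell^2\le|J|$, then
\begin{equation}\label{din}
\int_J\int_{B_{3\ell}}u_t^2\le2\delta(J)+C\ell^2|J|\qquad(\ell\le\tfrac13).
\end{equation}
If in addition $\lambda\le\ell$ on $J$, then $|\Lambda u|\le r^{-2}$ for $\ell\le r\le1$, and so
\begin{equation}\label{dall}
\int_J\int_{B_1}(u_t^2+u^2)\le2\delta(J)+C|J|.
\end{equation}
The central estimate of the paper is the following Harnack inequality.

\begin{prop}\label{harnack}
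There exist $\delta_0,C>0$ such that, if $u$ is admissible, $\ell=\max_{[-1,1]}\lambda$ and $\delta+\ell\le\delta_0$, then
\[
\lambda(t)\ge C^{-1}\ell^{\,1+C\delta}\quad\text{for all }t\in[-1,1].
\]
\end{prop}

We prove it in Section \ref{S9}, together with a version that has the sharp constant.

\section{Analysis of the Inner Region}\label{S7}

\begin{prop}\label{inner}
There exist $C_0,C>0$ such that for every $K\ge2$ there is $\delta_K>0$ with the following property. Let $u$ be admissible, and let $|t|\le1$, $\ell>0$, $\lambda(t)\le\ell$ and $\delta+\ell\le\delta_K$. Then
\begin{gather}
C_0^{-1}\lambda(t)^2-CK^{-2}\ell^2\le V_{K\ell}(t)\le C_0\lambda(t)^2+CK^{-2}\ell^2,\label{I1}\\
\int_{B_{K\ell}}u(t)^2\le\tfrac58V_{K\ell}(t)+CK^{-2}\ell^2,\label{I2}\\
|V_{K\ell}(t')-V_{K\ell}(t)|\le K^{-2}\ell^2\quad\text{for }|t'-t|\le K^{10}\ell^2.\label{I3}
\end{gather}
\end{prop}
\begin{proof}
Take any sequence of such triples $(u,t,\ell)$ with $\delta+\ell\to0$. It suffices to prove \eqref{I1} - \eqref{I3} along a subsequence, with $C_0$ and $C$ depending only on $M$. We translate $t$ to $0$, rescale $\ell$ to $1$, and call the resulting solutions $u_k$. We may assume that $\lambda(t)/\ell\to\lambda_*\in[0,1]$. For each fixed time and radius, $u_k$ satisfies \eqref{M} at all centers when $k$ is large. By \eqref{din}, $\pa_tu_k\to0$ in $L^2_{\rm loc}(\R^6\times\R)$.

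\medskip\noindent
{\it Step 1: the limit.}
By \eqref{M} and Rellich's theorem, along a subsequence $u_k(t)\to U$ in $L^2_{\rm loc}$, locally uniformly in $t$. The limit does not depend on $t$, and $\nabla U\in L^2$, $U\in L^3$. It solves $\Delta U+|U|U=0$ weakly, and hence classically \cite{BK}. We may also assume that the measures $(\int_0^1|\nabla u_k|^2dt)dx$ converge to a measure $\mu$. By \eqref{locE}, the oscillation of $\int\en(u_k)\varphi$ on a bounded time interval tends to zero. Averaging \eqref{Neh} over $t\in(0,1)$, we obtain
\begin{equation}\label{elimit}
\int\en(u_k(t))\varphi\to\frac16\int\varphi\,d\mu+\frac16\int U^2\Delta\varphi\quad\text{locally uniformly in }t.
\end{equation}
Using \eqref{Neh} again, we see that $|\nabla u_k|^2dxdt\rightharpoonup d\mu\,dt$. Hence $\mu(\R^6)\le M$.

The left-hand side of \eqref{small} is now $\int e^{-\frac{|x-x_0|^2}{16\tau}}(d\mu+\tau^{-1}U^2dx)$, since \eqref{M} controls the tails. It tends to $\mu(\{x_0\})$ as $\tau\to0$. Let $S$ be the finite set of points with $\mu(\{x\})\ge\ve_1$. By Lemma \ref{epsreg} and interior estimates, $(u_k,\nabla u_k)\to(U,\nabla U)$ locally uniformly on $(\R^6\setminus S)\times\R$. So $\mu$ is the sum of $|\nabla U|^2dx$ and of atoms at the points of $S$.

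\medskip\noindent
{\it Step 2: the region $r>\lambda_*$.}
There $\nabla u_k(0)$ is locally bounded, and $|U|\le\ve_0r^{-2}$. In \eqref{elimit} take $t=0$, use $\en\le\frac12|\nabla u_k|^2$, and let $\varphi$ concentrate at a point. This shows that $S\subset\{r\le\lambda_*\}$. Lemma \ref{elliptic} with $g=0$, $R\to\infty$ and $\ell\downarrow\lambda_*$ gives $|U|\le\lambda_*^2r^{-4}$ for $r>\lambda_*$. Hence $|\nabla U|\le C\lambda_*^2r^{-5}$ for $r>2\lambda_*$. Put
\[
m=\frac16\int r^2d\mu.
\]
Then $m\le C_0\lambda_*^2$. By Lemma \ref{steady}, $\int U^2\le\frac58m$. Since $\Delta\phi_K-6\eta_K$ is bounded and vanishes on $B_K$, \eqref{elimit} gives
\[
V_K[u_k(t)]\to\frac16\int\phi_Kd\mu+\frac16\int(\Delta\phi_K-6\eta_K)U^2=m+O(K^{-2})
\]
locally uniformly in $t$. This proves \eqref{I2}, \eqref{I3} and the upper bound in \eqref{I1}.

\medskip\noindent
{\it Step 3: $m\ge C_0^{-1}\lambda_*^2$.}
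We may assume $\lambda_*>0$, and then $\lambda_*=1$ by scaling. The points that realize the maximum in \eqref{radius} accumulate at some $x_*$ with $|x_*|=1$. If $x_*\in S$, then $m\ge\frac{\ve_1}6$. Otherwise $|U(x_*)|+|\nabla U(x_*)|\ge\ve_0$. On the other hand, $\|U\|_{H^1(B(x_*,1/2))}^2\le Cm$. If $m$ is small, the potential $|U|$ is small in $L^3(B(x_*,\frac12))$, and Moser's iteration and elliptic estimates give $|U(x_*)|+|\nabla U(x_*)|\le C\sqrt m$. Hence $m$ is bounded below by an absolute constant.
\end{proof}

\section{Analysis of the Outer Region}\label{S8}
In this section $0<\ell\le2^{-8}$, and $u$ is a solution on $[-1,1]$ such that
\begin{equation}\label{neck}
\begin{gathered}
|u|\le\ve_0r^{-2}\quad(\ell\le r\le1),\qquad\int_{B_R}u(t)^2\le MR^2\quad(R\le1),\\
\int_{-1}^1\int_{B_1}u_t^2\le M.
\end{gathered}
\end{equation}
We put
\[
\rho=\ell^{\frac25},\qquad\beta=\|u\|_{L^2(B_1\times(-1,1))},\qquad
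\bb(t)=\frac{\int\eta_\rho u(t)}{\int\eta_\rho}.
\]
Note that $\beta\le C$ and $\ell^2=\rho^5$. We also use the local Duhamel term
\begin{equation}\label{D}
D(x,t)=\int_{-1/2}^t\int_{B_{1/2}}G(x-y,t-s)\,|u|u(y,s)\,dyds.
\end{equation}

\begin{lem}\label{pointwise}
We have
\begin{equation}\label{O1}
|u|\le\ell^2r^{-4}+C\beta\quad\text{for }\ell\le r\le\tfrac12,\ t\in[-\tfrac12,1].
\end{equation}
For $t\in[0,1]$ we have
\begin{gather}
|D|\le C(\ell^2r^{-4}+\beta^2),\quad|\nabla u|\le C(\ell^2r^{-5}+1)\quad\text{for }2\ell\le r\le\tfrac14,\label{O2}\\
|\bb|\le C(\beta+\rho),\qquad|u-\bb|\le Cr\quad\text{for }\rho\le r\le\tfrac14.\label{O3}
\end{gather}
Furthermore,
\begin{equation}\label{O4}
\int_0^1\int_{B_{2\rho}}r^2u_t^2\le C\ell^2|\log\ell|\int_{-1}^1\int_{B_{3\ell}}u_t^2+C\rho^8.
\end{equation}
\end{lem}
\begin{proof}
Put $\bar z=r^{-1}(r^2+t+1)^{-1/2}$ and $\xi=\frac{r^2}{r^2+t+1}\in(0,1]$. Then
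\[
\frac{r^2(\bar z_t-\Delta\bar z)}{\bar z}=-\frac\xi2+4(1+\xi)-(1+\xi)^2+2\xi(1-\xi)\ge\frac52.
\]
Thus $\bar z$ and $r^{-3}$ are supersolutions for the potential $\ve_0r^{-2}$. By comparison, $|u|\le\ve_0(\ell r^{-3}+2\bar z)$ for $\ell\le r\le1$. Hence
\begin{equation}\label{pot}
2|u|\le P_\ell\quad\text{for }\ell\le r\le1,\ t\ge-\tfrac34.
\end{equation}
Lemma \ref{linear} with $Z=|u|$ gives \eqref{O1}.

In \eqref{D} we use $\int_{B_\ell}u^2\le M\ell^2$, and $u^2\le C(\ell^4|y|^{-8}+\beta^2)$ for $|y|>\ell$. For $k=0,1$ and $r\ge2\ell$ we get
\[
|\nabla^kD|\le\frac{C\ell^2}{r^{4+k}}+C\int_{\ell<|y|<\frac12}\frac{\ell^4|y|^{-8}+\beta^2}{|x-y|^{4+k}}dy\le C\Big(\frac{\ell^2}{r^{4+k}}+\beta^2\Big).
\]
The function $u-D$ solves the heat equation in $B_{1/2}\times(-\frac12,1]$, and its $L^1$ norm there is at most $C$. So its gradient is bounded in $B_{1/4}\times[0,1]$. This proves \eqref{O2}.

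The bound on $\bb$ follows from \eqref{O1}, $\int_{B_{2\ell}}|u|\le C\ell^4$ and $\ell^2\rho^{-4}=\rho$. If $2\ell\le|y|\le2\rho$ and $\rho\le|x|\le\frac14$, then \eqref{O2} gives $|u(y)-u(x)|\le C(\ell^2|y|^{-4}+|x|)$. Averaging in $y$ proves \eqref{O3}.

To prove \eqref{O4}, we define
\[
Z(x,t)=\Big(\int_0^1u_t(x,t+\tau)^2d\tau\Big)^{\frac12}\quad\text{for }t\in[-\tfrac12,0].
\]
By \eqref{pot} and Kato's inequality for functions with values in $L^2(0,1)$, we have $Z_t-\Delta Z\le P_{2\ell}Z$ for $2\ell<r<1$. If $|x|=2\ell$, the potential is bounded by $\ell^{-2}$ on $B(x,\ell)$. Hence
\[
u_t(x,t)^2\le C\ell^{-8}\int_{t-\ell^2}^t\int_{B(x,\ell)}u_t^2.
\]
Therefore $Z^2\le C\ell^{-6}d$ on $r=2\ell$, where $d=\int_{-1}^1\int_{B_{3\ell}}u_t^2$. Also $\|Z\|_{L^1}\le C$ by \eqref{neck}. Lemma \ref{linear} gives
\[
Z(x,0)\le C(\ell\sqrt d\,r^{-4}+1)\quad\text{for }2\ell\le r\le\tfrac12.
\]
We integrate $r^2Z(x,0)^2$ over $2\ell<r<2\rho$. The ball $B_{2\ell}$ contributes at most $4\ell^2d$.
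\end{proof}

\begin{prop}\label{outer}
For $0\le t_1\le t_2\le1$,
\begin{equation}\label{balance}
V_\rho(t_2)-V_\rho(t_1)=4\int_{t_1}^{t_2}\bb(t)\int_{B_\rho}|u|u\,dxdt-\int_{t_1}^{t_2}\!\!\int\phi_\rho u_t^2+O(\ell^{\frac{12}5}).
\end{equation}
For $t\in[0,1]$ and $2\ell\le\rho'\le\rho$,
\begin{equation}\label{change}
|V_\rho(t)-V_{\rho'}(t)|+\int_{B_\rho\setminus B_{\rho'}}u^2\le C\Big(\frac{\ell^4}{\rho'^2}+\ell^{\frac{12}5}\Big),\qquad\int_{B_\rho}u^2\le C\ell^2.
\end{equation}
\end{prop}
\begin{proof}
Note that $\rho^6=\ell^{\frac{12}5}$. For $2\ell\le r\le2\rho$ we have $r^2|\en|+u^2\le C(\ell^4r^{-8}+1)$. This gives \eqref{change}.

Write $\eta=\eta_\rho$. By \eqref{dF} and \eqref{Poh},
\[
\dot V_\rho+\int\phi_\rho u_t^2=\int\eta_r(u_r\Lambda u-r\en).
\]
The function $\eta_r=O(\rho^{-1})$ is supported in $\rho\le r\le2\rho$. There $|u|+|\nabla u|\le C$ and $|u-\bb|\le C\rho$. Hence the right-hand side equals $2\bb\int\eta_ru_r+O(\rho^6)$. By the equation,
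\[
\int\eta_ru_r=-\int\eta\Delta u=\int\eta|u|u-\int\eta u_t=2\int_{B_\rho}|u|u+O(\rho^6)-\dot\bb\int\eta.
\]
The term $2\bb\dot\bb\int\eta$ is the derivative of $\bb^2\int\eta=O(\rho^6)$. Integration in time gives \eqref{balance}.
\end{proof}

\section{Harnack Inequality for the Bubbling Radius}\label{S9}
We first show that changing the radius by a large factor in a short time costs a dissipation of order $|\log\lambda|^{-1}$.

\begin{lem}\label{step}
There exist $c,\vartheta,\delta_0\in(0,1)$ with the following property. Let $u$ be admissible, let $I\subset[-1,1]$ be a compact interval, and let $\ell=\max_I\lambda>0$. If
\[
\delta+\ell\le\delta_0,\qquad|I|\le c,\qquad\delta(I)|\log\ell|\le c,
\]
then $\lambda\ge\vartheta\ell$ on $I$.
\end{lem}
\begin{proof}
Put $t_0=\min I$ and $L=|\log\ell|$. Let $K$ be large and $\delta_0\le\delta_K$. We claim that
\begin{equation}\label{osc}
|V_{K\ell}(t)-V_{K\ell}(t_0)|\le C(K^{-2}+\sqrt c)\ell^2\quad\text{for }t\in I,
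\end{equation}
where $C$ does not depend on $K$ or $c$. Assume this. We use \eqref{I1} at $t$ and at a time where $\lambda=\ell$. This gives
\[
C_0\lambda(t)^2\ge\big(C_0^{-1}-C(K^{-2}+\sqrt c)\big)\ell^2.
\]
The lemma follows by fixing $K$ large and $c$ small.

If $t-t_0\le K^{10}\ell^2$, then \eqref{osc} follows from \eqref{I3}. Otherwise we put
\[
s_i=t_0+(\tfrac23)^{N-i}(t-t_0)\qquad(0\le i\le N),
\]
where $N$ is the least integer with $s_0-t_0\le K^{10}\ell^2$. Then $N\le CL$. For $i<N$, let
\[
\tau_i=s_{i+1}-s_i,\quad J_i=[s_i-\tau_i,s_i+\tau_i],\quad\ell_i=\tfrac\ell{\sqrt{\tau_i}},\quad\rho_i=\ell_i^{\frac25}\sqrt{\tau_i}=\ell\,\ell_i^{-\frac35}.
\]
The intervals $J_i=[t_0+\tau_i,t_0+3\tau_i]$ lie in $I$ and have bounded overlap. The numbers $\ell_i$ decrease geometrically, and $\ell_0\le2K^{-5}$. Hence
\[
\sum_i\ell_i^{\frac25}\le CK^{-2},\qquad K\ell\le\rho_0\le\rho_1\le\cdots.
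\]
The solution $\tau_iu(\sqrt{\tau_i}\,\cdot,s_i+\tau_i\,\cdot)$ satisfies \eqref{neck} with $\ell_i$ in place of $\ell$. Let $\beta_i$ be its norm in $L^2(B_1\times(-1,1))$. By Proposition \ref{outer}, \eqref{O3}, \eqref{O4} and \eqref{din},
\begin{equation}\label{piece}
|V_{\rho_i}(s_{i+1})-V_{\rho_i}(s_i)|\le C\ell^2\big(\beta_i+\ell_i^{\frac25}+L\delta(J_i)+L\ell^2\tau_i\big).
\end{equation}

We now bound $\beta_i$ by the dissipation. For each time in $I$, Lemma \ref{elliptic} with $R=1$ and $g=u_t$ gives
\[
\int_{B_{\sqrt{\tau_i}}}u^2\le C\ell^2+C\tau_i^2\int_{B_1}(u_t^2+u^2).
\]
By \eqref{dall},
\[
\beta_i^2=\tau_i^{-2}\int_{J_i}\int_{B_{\sqrt{\tau_i}}}u^2\le C\big(\ell_i^2+\delta(J_i)+\tau_i\big).
\]
Since $N\le CL$, the Cauchy - Schwarz inequality yields
\[
\sum_i\beta_i\le C\big(K^{-5}+\sqrt{L\delta(I)}+\sqrt{|I|}\big)\le C(K^{-2}+\sqrt c).
\]
So the sum of the right-hand sides of \eqref{piece} is at most $C(K^{-2}+\sqrt c)\ell^2$.

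It remains to change the radii by means of \eqref{change}. Passing from $\rho_{i-1}$ to $\rho_i$ at time $s_i$ costs at most $C\ell^2\ell_i^{2/5}$. Passing from $K\ell$ to $\rho_0$ at time $s_0$, or from $\rho_{N-1}$ to $K\ell$ at time $t$, costs at most $CK^{-2}\ell^2$. Finally \eqref{I3} compares the times $s_0$ and $t_0$. This proves \eqref{osc}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{harnack}]
We may assume $\ell>0$. Put $L=|\log\ell|$. Divide $[-1,1]$ into $N\le C(1+\delta L)$ consecutive closed intervals $I$ with $|I|\le c$ and $\delta(I)\le\frac c{2L}$. If $\delta+\ell$ is small, then $N|\log\vartheta|\le L$, that is, $\vartheta^N\ell\ge\ell^2$. We apply Lemma \ref{step} first to an interval on which $\lambda$ attains the value $\ell$, and then successively to its neighbors in both directions. By induction, the maximum of $\lambda$ on each interval is at least $\vartheta^N\ell\ge\ell^2$, so the hypothesis of the lemma always holds. We obtain $\lambda\ge\vartheta^N\ell\ge C^{-1}\ell^{1+C\delta}$.
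\end{proof}

\begin{prop}\label{sharp}
There exist $K_0,C>0$ such that for every $K\ge K_0$ there is $\delta_K'>0$ with the following property. Let $u$ be admissible, with $\ell=\max_{[-1,1]}\lambda>0$ and $\delta+\ell\le\delta_K'$. Then $v(t)=V_{K\lambda(t)}(t)$ satisfies $C^{-1}\lambda^2\le v\le C\lambda^2$ on $[-1,1]$, and
\[
\log\frac{v(0)}{v(1)}\le\frac52\int_0^1|\bb|dt+CK^{-2}+CK^2\delta\,|\log v(0)|,
\]
where $\bb$ is defined in Section \ref{S8}.
\end{prop}
\begin{proof}
By Proposition \ref{harnack}, $\lambda>0$ on $[-1,1]$. The first assertion is \eqref{I1} with $\lambda(t)$ in place of $\ell$. In particular $v(0)\le\ell$, so that $|\log\ell|\le|\log v(0)|$.

If $\delta|\log\ell|\ge K^{-2}$, Proposition \ref{harnack} gives
\[
\log\tfrac{v(0)}{v(1)}\le C+C\delta|\log\ell|\le CK^2\delta|\log\ell|.
\]
Let $\delta|\log\ell|<K^{-2}$. Then Proposition \ref{harnack} gives $\lambda\ge C^{-1}\ell$, and so $2\ell\le K\lambda\le\rho$ if $K_0$ is large and $\delta_K'$ is small. By \eqref{change} and \eqref{I2}, on $[0,1]$ we have
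\[
V_\rho=(1+O(K^{-2}))v,\qquad\int_{B_\rho}u^2\le\tfrac58V_\rho+CK^{-2}\ell^2.
\]
By \eqref{O4} and \eqref{din}, the last two terms in \eqref{balance} are $O(K^{-2}\ell^2)$. Hence
\[
V_\rho(t)\le(1+CK^{-2})V_\rho(1)+\frac52\int_t^1|\bb|V_\rho\quad\text{for }t\in[0,1].
\]
Gronwall's inequality completes the proof.
\end{proof}

We will combine this with an elementary fact.

\begin{lem}\label{seq}
Let $L_j,d_j\ge0$ and $\sum d_j<\infty$. If $L_{j+1}\le(1+d_j)L_j+A$ for all large $j$, where $A\in\R$, then $0\le\limsup_{j\to\infty}L_j/j\le A$.
\end{lem}
\begin{proof}
The products $\Pi_j=\prod_{i<j}(1+d_i)$ have a finite limit. Sum the inequalities $L_{j+1}/\Pi_{j+1}\le L_j/\Pi_j+A/\Pi_{j+1}$ and divide by $j$.
\end{proof}

\section{Proofs of the Theorems}\label{S10}
\subsection{Proof of Theorems \ref{T1} and \ref{T3}}
After translations we may assume that $a=0$ and that $u_0$, $\nabla u_0$ are bounded. Then \eqref{M} holds. Let $w$ be the solution in selfsimilar variables around $(0,T)$.

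\medskip\noindent
{\it Step 1: \eqref{conv} holds with some $\kappa\in\{0,1,-1\}$.}
We apply \eqref{Poh} with $\varphi=G(y,1)$ and \eqref{Neh} with $\varphi=|y|^2G(y,1)$ to $w$, for which $g=w_s+\frac12\Lambda w$. The terms containing only $w^2$ cancel, and we obtain the identity of Giga - Kohn \cite{GK1} in the form
\[
\int|y|^2|\nabla w|^2d\gamma=\int w_s\,(2|y|^2w-12\Lambda w)\,d\gamma.
\]
Since \eqref{M} holds at all centers, $\int(1+|y|^4)w^2d\gamma\le C$ for large $s$. Hence \eqref{GK} gives
\begin{equation}\label{flat}
\int_s^{s+1}\!\!\int\big(|y|^2|\nabla w|^2+w_s^2\big)d\gamma ds\to0\quad\text{as }s\to\infty.
\end{equation}
By \eqref{GK} and Rellich's theorem, any sequence $s_k\to\infty$ has a subsequence along which $w(s_k+s)$ converges in $L^2_{\rm loc}$, locally uniformly in $s$. By \eqref{flat} the limit is a constant $\kappa$, and by the equation $|\kappa|\kappa=\kappa$. Since $w(s)$ is continuous in $s$, the constant does not depend on the sequence.

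Put $q=\frac{\ve_0^2}{10}$ and $q'=-\log(1-q)$, and define
\[
t_j=T-(1-q)^j,\qquad\tau_j=t_{j+1}-t_j,\qquad u_j(x,t)=\tau_ju(\sqrt{\tau_j}x,t_j+\tau_jt).
\]
For large $j$, $u_j$ is admissible. We take $\alpha(t)=\frac q{2(1-qt)}$. Then $\pa_tu_j-\alpha\Lambda u_j$ is a rescaling of $w_s$. By \eqref{GK}, the corresponding dissipations $\delta_j$ satisfy
\[
\sum_j\delta_j<\infty.
\]
We have $u_j\to\frac{\kappa q}{1-qt}$ in $L^2_{\rm loc}$ and $r\nabla u_j\to0$ in $L^2_{\rm loc}$. Together with \eqref{M}, this gives \eqref{small} for each $x_0\ne0$ and small $\tau$. So \eqref{conv} holds in $C^1_{\rm loc}(\R^6\setminus\{0\})$. Since $\ve_0^2<\ve_0$, it follows that
\[
\lambda(t)=o(\sqrt{T-t}).
\]
In particular, for large $j$ and $|t|\le1$, the radius of $u_j$ in the sense of Section \ref{S6} is $\lambda(t_j+\tau_jt)/\sqrt{\tau_j}$, and it tends to zero uniformly. The intervals $[t_j-\tau_j,t_{j+1}]$ overlap. By Proposition \ref{harnack}, either $\lambda(t)=0$ for all $t$ near $T$, or $\lambda(t)>0$ for all $t$ near $T$.

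\medskip\noindent
{\it Step 2: the case $\lambda=0$.}
We apply \eqref{O1} to $u_j$ and let $\ell\to0$. This shows that $w$ is bounded near $y=0$. Hence $w\to\kappa$ in $C^1_{\rm loc}(\R^6)$. Suppose that $\kappa=0$. Then \eqref{flat}, the bound on $\int|y|^4w^2d\gamma$ and monotonicity give $\cE_{0,T}(t)\to0$. Since $\cE_{x,T}(t)$ is continuous in $x$, Lemma \ref{regpoint} shows that $0$ is not a blowup point. Therefore $\kappa=\pm1$.

\medskip\noindent
{\it Step 3: the case $\lambda>0$.}
If $w$ were bounded, its gradient would be bounded, and $\lambda(t)=o(\sqrt{T-t})$ would force $\lambda=0$. So the blowup is of type II. Let $\bb_j$ be the function $\bb$ of $u_j$ in Proposition \ref{sharp}. By \eqref{O3} and the convergence for $x\ne0$, we have $\bb_j\to\frac{\kappa q}{1-qt}$ uniformly on $[0,1]$. Hence $\int_0^1|\bb_j|\to|\kappa|q'$.

Fix $K\ge K_0$ and put
\begin{equation}\label{Lj}
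L_j=\log\frac{\tau_j}{V_{K\lambda(t_j)}(t_j)}=\log\frac{\tau_j}{\lambda(t_j)^2}+O(1).
\end{equation}
Then $L_j\to\infty$. Since $\log\frac{\tau_{j+1}}{\tau_j}=-q'$, Proposition \ref{sharp} gives, for large $j$,
\[
L_{j+1}\le(1+CK^2\delta_j)L_j+\big(\tfrac52|\kappa|-1\big)q'+CK^{-2}.
\]
We apply Lemma \ref{seq} and then let $K\to\infty$. Since $jq'=|\log(T-t_j)|$, we obtain
\[
0\le\limsup_{j\to\infty}\frac1{|\log(T-t_j)|}\log\frac{T-t_j}{\lambda(t_j)^2}\le\frac52|\kappa|-1.
\]
Therefore $\kappa=\pm1$, and $\lambda(t_j)\ge(T-t_j)^{\frac54+o(1)}$. Proposition \ref{harnack} extends this bound to all $t$. Theorems \ref{T1} and \ref{T3} are proved.\qed

\subsection{Proof of Theorem \ref{T2}}
Let $u_0\in L^3$ and $T<\infty$. For fixed $t_1\in(0,T)$, the functions $u(t_1)$ and $\nabla u(t_1)$ belong to $L^3\cap L^\infty$. Hence $\cE_{x,T}(t_1)\to0$ as $|x|\to\infty$. By Lemma \ref{regpoint}, $u$ stays bounded outside a large ball as $t\to T$. So there is a blowup point $a$, and Theorem \ref{T1} applies. By scale invariance and Fatou's lemma, $\liminf_{t\to T}\|u(t)\|_{L^3}^3\ge|B_A|$ for every $A>0$. This proves (i).

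Let $u_0\in\dot H^1$. By \eqref{conv}, for every $A>0$,
\[
\int_{T-\tau}^{T-\frac\tau2}\|u_t\|_2^2dt\ge\frac2\tau\int_{B(a,A\sqrt\tau)}|u(T-\tfrac\tau2)-u(T-\tau)|^2\to2|B_A|\quad\text{as }\tau\to0.
\]
Summing over dyadic $\tau$ and using the energy identity, we obtain (ii).

By continuous dependence on the data, $T$ is lower semicontinuous. Let $T<\sigma<\infty$, and let $w$ be the solution in selfsimilar variables around $(a,\sigma)$. Apply the last computation to $w$ on the ball $|y|<\sqrt\tau$. It shows that $\cE_{a,\sigma}$ decreases on $[T-\tau,T-\frac\tau2]$ by at least a fixed positive amount, for all small $\tau$. Hence $\cE_{a,\sigma}(t_1)<0$ for some $t_1<T$. This inequality persists for nearby data. Since $\cE_{a,\sigma}\ge0$ for solutions that exist up to time $\sigma$, the nearby solutions blow up before $\sigma$. This proves (iii).\qed

\subsection{Proof of Theorem \ref{T4}}
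We take $a=0$. The bound \eqref{M} holds with $t_0=1$. Since $0\le\cE_{0,\sigma}(t)\to(4\pi)^{-3}E[u(t)]$ as $\sigma\to\infty$, we have $E[u(t)]\ge0$. Hence $\int_1^\infty\|u_t\|_2^2dt<\infty$.

\begin{lem}\label{morawetz}
We have
\[
\mathcal N=\int_1^\infty{\sf n}(t)dt<\infty,\quad\text{where }{\sf n}(t)=\int\frac{u^2+r^2|\nabla u|^2}{(t+r^2)^2}dx.
\]
\end{lem}
\begin{proof}
Put $\phi=\frac{r^2}{t+r^2}$ and $\omega=-\phi_t=\frac{r^2}{(t+r^2)^2}$. Since $u\in C_t\dot H^1$ and $u_t\in L^2_tL^2$, a cut off argument and Hardy's inequality justify \eqref{dF} for $\phi$ and \eqref{Neh} for $\omega$. After an integration by parts, \eqref{Neh} gives
\[
6F_\omega=\int\omega\Big|\nabla u+\frac{2xu}{r^2}\Big|^2+\int\big(4\omega+(r\pa_r)^2\omega\big)\frac{u^2}{r^2}-2\int\omega uu_t.
\]
Here $(r\pa_r)^2\omega=(4-24\phi(1-\phi))\omega\ge-2\omega$. So the first two terms are together at least $c\,{\sf n}(t)$. Both $\omega$ and $\frac{\phi_r}r=\frac{2t}{(t+r^2)^2}$ are at most $\frac2{t+r^2}$. Therefore \eqref{dF} yields
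\[
\frac d{dt}F_\phi\le-c\,{\sf n}(t)+C\|u_t\|_2^2.
\]

It remains to bound $F_\phi$ from below along a sequence of times. For $R>0$, consider the selfsimilar variables around $(0,t+R^2)$. At time $t$ we have $w_s=R^4u_t(Ry,t)-\frac12\Lambda w$, and
\[
\int ww_sd\gamma=\frac12\int(|\nabla w|^2+w^2)d\gamma-3\cE,\qquad
\int w\Lambda w\,d\gamma=\int\big(\tfrac{|y|^2}4-1\big)w^2d\gamma.
\]
Together with \eqref{GK}, this gives for all $R>0$
\[
\int_{B_R}u^2\le CR^2,\qquad\int_{B_R}|\nabla u|^2\le C(1+R\|u_t\|_2).
\]
Summing over $R=2^k\sqrt t$, we obtain
\[
F_\phi\ge E[u(t)]-\int\frac{t|\nabla u|^2}{2(t+r^2)}-\int\frac{2tu^2}{(t+r^2)^2}\ge-C(1+\sqrt t\|u_t\|_2).
\]
The right-hand side is bounded along a sequence $t\to\infty$.
\end{proof}

Put $t_j=(\frac{11}{10})^j$, $\tau_j=t_{j+1}-t_j$ and $u_j(x,t)=\tau_ju(\sqrt{\tau_j}x,t_j+\tau_jt)$. For large $j$, $u_j$ is admissible with $\alpha=0$. Let $\beta_j=\|u_j\|_{L^2(B_1\times(-1,1))}$. Then
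\begin{equation}\label{sums}
\sum_j(\delta_j+\beta_j^2)<\infty.
\end{equation}
By Lemma \ref{morawetz}, $u_j$ and $r\nabla u_j$ tend to zero in $L^2_{\rm loc}$. By Lemma \ref{epsreg}, $u_j$ and $\nabla u_j$ tend to zero locally uniformly for $x\ne0$. Hence $\lambda(t)=o(\sqrt t)$. As before, either $\lambda(t)=0$ for all large $t$, or $\lambda(t)>0$ for all large $t$.

\medskip\noindent
{\it Step 1: the case $\lambda=0$.}
Here (i) and (iii) are trivial, and we show that $E[u(t)]\to0$. By \eqref{O1} with $\ell\to0$, the convergence of $u_j$ and $\nabla u_j$ is uniform near $x=0$ as well. Hence $\int_{B_{2\sqrt t}}|\en(u(t))|\to0$. Fix $t>t_0\ge1$, and integrate \eqref{locE} over $(t_0,t)$ with $\varphi=1-\chi(\frac r{\sqrt t})$. This gives
\[
\int\en(u(t))\varphi\le\int\en(u(t_0))\varphi+C\mathcal N^{\frac12}\Big(\int_{t_0}^\infty\|u_t\|_2^2\Big)^{\frac12}.
\]
Letting $t\to\infty$ and then $t_0\to\infty$, we get $E[u(t)]\to0$. From now on, $\lambda(t)>0$ for $t\ge t_*$.

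\medskip\noindent
{\it Step 2: the lower bound.}
Define $L_j$ by \eqref{Lj}. By \eqref{O3} and \eqref{sums}, $\bb_j\to0$ uniformly. Proposition \ref{sharp} gives, for large $j$,
\[
L_{j+1}\le(1+CK^2\delta_j)L_j+\log\tfrac{11}{10}+CK^{-2}.
\]
We apply Lemma \ref{seq} and let $K\to\infty$. This gives $\lambda(t_j)\ge t_j^{-o(1)}$. By Proposition \ref{harnack}, $\lambda(t)\ge t^{-o(1)}$.

\medskip\noindent
{\it Step 3: the upper bound in terms of the background.}
Put
\[
\bar\lambda(t)=\max_{[t_*,t]}\lambda,\qquad\bar\lambda_j=\bar\lambda(t_{j+1}),\qquad\ell_j=\tfrac{\bar\lambda_j}{\sqrt{\tau_j}},\qquad\rho_j=\ell_j^{\frac25}\sqrt{\tau_j}.
\]
Then $\ell_j\to0$. We apply Sections \ref{S7} and \ref{S8} to $u_j$ with $\ell=\ell_j$, and return to the original variables. For $t\in[t_j,t_{j+1})$, let $W(t)=V_{\rho_j}(t)$ and $\bb(t)=\int\eta_{\rho_j}u(t)/\int\eta_{\rho_j}$. By \eqref{O3}, $t\,\bb(t)\to0$. Since $K$ is arbitrary, \eqref{I1}, \eqref{I2} and \eqref{change} give
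\begin{equation}\label{W1}
\begin{gathered}
C_0^{-1}\lambda(t)^2-o(\bar\lambda_j^2)\le W(t)\le C_0\lambda(t)^2+o(\bar\lambda_j^2),\\
\int_{B_{\rho_j}}u(t)^2\le\tfrac58W(t)+o(\bar\lambda_j^2).
\end{gathered}
\end{equation}
We drop the dissipation in \eqref{balance}. For $t_j\le t'\le t''<t_{j+1}$ we get
\begin{equation}\label{W2}
W(t'')-W(t')\le4\int_{t'}^{t''}|\bb|\int_{B_{\rho_j}}u^2\,dxdt+C\ell_j^{\frac25}\bar\lambda_j^2.
\end{equation}
These estimates also hold at $t_{j+1}$, with $W$ replaced by its left limit. The right-hand side of \eqref{W2} is $o(\bar\lambda_j^2)$. Hence $\lambda(t)^2\le C_0^2\lambda(t_j)^2+o(\bar\lambda_j^2)$ on $[t_j,t_{j+1}]$, and so $\bar\lambda_j\le C\bar\lambda_{j-1}$. Thus $\rho_{j-1}\le\rho_j\le C\rho_{j-1}$. By \eqref{change}, the jump of $W$ at $t_j$ is at most $C\ell_j^{2/5}\bar\lambda_j^2$.

Given $\nu>0$, fix a large $j_0$, and put $\bar W(t)=\max\{\bar\lambda(t_{j_0})^2,\sup_{[t_{j_0},t]}W\}$. By \eqref{W1}, $\bar\lambda^2\le C\bar W$. We sum \eqref{W2} and the jumps. The error $\ell_j^{2/5}\bar\lambda_j^2$ is comparable to the same quantity on the preceding interval. Hence
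\[
\bar W(t)\le C_\nu+\int_{t_{j_0}}^t\Big\{\big(\tfrac52+2\nu\big)|\bb(s)|+\frac Cs\Big(\frac{\bar\lambda(s)}{\sqrt s}\Big)^{\frac25}\Big\}\bar W(s)ds.
\]
The expression in braces is $o(\frac1s)$. So Gronwall's inequality gives $\bar\lambda(t)\le t^{o(1)}$. With Steps 1 and 2, this proves (ii). It also shows that $\sum\ell_j^{2/5}<\infty$, and that the second term in the braces is integrable. Therefore
\begin{equation}\label{upper}
\bar\lambda(t)\le C_\nu\exp\Big(\big(\tfrac54+\nu\big)\int_{t_{j_0}}^t|\bb(s)|ds\Big).
\end{equation}

\medskip\noindent
{\it Step 4: $\bb(t)-\theta(0,t)$ is integrable at infinity.}
Let $t\in[t_j,t_{j+1})$ and $|x|=\rho_j$. By \eqref{O3} and $\|\nabla\theta(t)\|_\infty\le Ct^{-3/2}$,
\[
|\bb(t)-u(x,t)|+|\theta(x,t)-\theta(0,t)|\le Ct^{-1}\ell_j^{\frac25}.
\]
In Duhamel's formula
\[
u(x,t)-\theta(x,t)=\int_0^t\!\!\int G(x-y,t-s)\,|u|u\,dyds,
\]
we first consider the region $|y|<\frac12\sqrt{\tau_j}$, $s>t_j-\frac12\tau_j$. By \eqref{O2} it contributes at most $Ct^{-1}(\ell_j^{2/5}+\beta_j^2)$. Outside this region, $G(x-y,t-s)\le C(t+|y|^2)^{-3}$. Hence
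\[
\int_{t_{j_0}}^\infty|\bb(t)-\theta(0,t)|dt\le C\sum_j\big(\ell_j^{\frac25}+\beta_j^2\big)+C\int_0^\infty\!\!\int\frac{u^2\,dyds}{(1+s+|y|^2)^2}.
\]
This is finite by \eqref{sums} and Lemma \ref{morawetz}. So \eqref{upper} gives the first assertion of (i). By the inequalities of Jensen and Hardy,
\[
\int_0^\infty s\,\theta(0,s)^2ds\le\int u_0(y)^2\int_0^\infty sG(y,s)ds\,dy=C\int\frac{u_0^2}{|y|^2}<\infty.
\]
Hence $\int_1^t|\theta(0,s)|ds=o(\sqrt{\log t})$, which completes the proof of (i).

\medskip\noindent
{\it Step 5: proof of {\rm(iii)}.}
If $u_0\in L^2$, then $|\theta(0,s)|\le Cs^{-3/2}$, so the hypothesis of (iii) holds. Under this hypothesis, $\bb$ is integrable and $\bar\lambda$ is bounded. By \eqref{W1}, $W$ is bounded. By \eqref{W2} and the bound on the jumps, $\sup_{t''\ge t'}(W(t'')-W(t'))\to0$ as $t'\to\infty$. So $W$ has a finite limit $W_\infty$. Finally \eqref{W1} gives
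\[
C_0^{-1}\limsup_{t\to\infty}\lambda(t)^2\le W_\infty\le C_0\liminf_{t\to\infty}\lambda(t)^2.
\]
Theorem \ref{T4} is proved.\qed

\end{document}
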